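\documentclass[10pt]{article}

\usepackage{mathptmx,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\nid}{\noindent}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\pr}[1]{\left(#1\right)}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\E}{\mathbf{E}}

\begin{document}

\title{\textbf{Divisibility in free groups and\\ the diameter of the symmetric group}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\nid We prove that the divisibility function of a nonabelian free group grows at least as fast as $\exp(c\sqrt{\log n/\log\log n})$. Equivalently, $\Sym(n)$ satisfies a law of length $\exp(O((\log n)^2\log\log n))$. The main step is to prove this same bound for the diameter of every connected Cayley graph of $\Alt(n)$ or $\Sym(n)$. For both laws and diameters, the best previous bound had $(\log n)^4$ in place of $(\log n)^2$.
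\end{abstract}

\nid MSC classes: 20E26, 20B30, 20F69
\vskip.05in
\nid keywords: \emph{free groups, residual finiteness, group laws, symmetric groups, diameter.}

\section{Introduction}

\nid This article has two aims. The first is to find short elements of a free group that lie in every subgroup of small index. The second, on which the first depends, is to bound the diameter of the symmetric group for an arbitrary generating set.\smallskip

\nid Let $\Gamma$ be a group with finite generating set $X$. The \emph{divisibility function} of $\Gamma$ is defined on nontrivial elements by
\[ \D_\Gamma(\gamma)=\min\set{[\Gamma:H]~:~H\le\Gamma,\ \gamma\notin H}, \]
and $\max\D_{\Gamma,X}(n)$ is its maximum over the nontrivial elements of word length at most $n$.\smallskip

\nid \textbf{Question 1.} \emph{How fast does $\max\D_{F_m,X}(n)$ grow when $F_m$ is free of rank $m\geq 2$?}\smallskip

\nid Bogopolski asked whether the growth is logarithmic. The main theorem of Bou-Rabee--McReynolds \cite{BM} is that it is not. The best lower bound to date, $\exp(c(\log n/\log\log n)^{1/4})$, is due to Kozma--Thom \cite{KT}. In the other direction, Buskin \cite{Bus} proved the upper bound $n/2+2$, which Beker--Mili\'cevi\'c--Mrazovi\'c \cite{BMM} recently lowered to $2n/5+O(1)$. Our first result doubles the exponent in the bound of Kozma and Thom.

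\begin{thm}\label{Divisibility}
There is an absolute constant $c>0$ such that, if $\Gamma$ is finitely generated and contains a nonabelian free group, then for all sufficiently large $n$,
\[ \max\D_{\Gamma,X}(n)\geq \exp\pr{c\sqrt{\frac{\log n}{\log\log n}}}. \]
\end{thm}

\nid A nontrivial word in $F_2$ lies in every subgroup of index at most $n$ exactly when it is a \emph{law} for $\Sym(n)$, that is, when it vanishes on every pair of elements of $\Sym(n)$. Let $\alpha(n)$ be the length of the shortest such law. Theorem \ref{Divisibility} is a reformulation of the next result.

\begin{thm}\label{Laws}
$\alpha(n)\leq \exp\pr{O((\log n)^2\log\log n)}$.
\end{thm}

\nid The bound in \cite{KT} is $\exp(O((\log n)^4\log\log n))$. It is inherited from the best known answer to a second question.\smallskip

\nid \textbf{Question 2.} \emph{What is the largest diameter $\Delta(n)$ of a connected Cayley graph of $\Alt(k)$ or $\Sym(k)$ with $k\leq n$?}\smallskip

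\nid Helfgott--Seress \cite{HS} proved that $\Delta(n)\leq\exp(O((\log n)^4\log\log n))$, and this has remained the record (see \cite{EMST}). Most of our work goes into improving it.

\begin{thm}\label{Diameter}
$\Delta(n)\leq \exp\pr{O((\log n)^2\log\log n)}$.
\end{thm}

\nid A reduction of Eberhard--Maini--Sabatini--Tracey \cite{EMST} then gives the following.

\begin{cor}\label{Transitive}
Every connected Cayley graph of a transitive subgroup of $\Sym(n)$ has diameter at most $\exp(O((\log n)^2\log\log n))$.
\end{cor}

\nid One would like polynomial bounds throughout. For $\Delta(n)$ this is Babai's conjecture for alternating groups \cite{BS}, and for $\alpha(n)$ it is \cite[Problem 4.2]{BT}. We do not prove either statement. The end of Section \ref{DiameterSection} indicates where our method stops.\smallskip

\nid The proof of Theorem \ref{Diameter} builds on several earlier ideas. From \cite{HS}, and from Babai \cite{Bab82} and Pyber \cite{Pyb} before it, we take the use of stabilizer chains, the splitting of orbits by random conjugates, and the comparison of pointwise with setwise stabilizers. We also use Bochert's construction of $3$--cycles \cite{Boc}. The main new ingredient is to apply the least common multiple construction of \cite{BM} to \emph{subgroups} of $\Sym(n)$. This singles out one orbit along which to continue a stabilizer chain. As a result, the induction passes from degree $n$ to degree $\sqrt n$ in one step. The deduction of Theorem \ref{Laws} from Theorem \ref{Diameter} follows the method of \cite{KT}. Like \cite{HS} and \cite{KT}, we depend on the classification of finite simple groups, here through (B) and (C) below.

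\section{Word length and stabilizer chains}\label{Preliminary}

\nid This section records the results that we quote, together with some elementary inequalities.

\paragraph{\textbf{Notation.}} The letters $C$ and $c$ denote positive absolute constants that may change from line to line. Constants with subscripts stay fixed. We always take $n$ sufficiently large. Until Section \ref{LawSection}, $G$ is $\Alt(\Omega)$ or $\Sym(\Omega)$ with $\abs{\Omega}=n$, and a generating set of $G$ is fixed. We write $\norm{g}$ for word length, and set
\[ B(t)=\set{g\in G~:~\norm{g}\leq t},\qquad \beta(t)=\log\abs{B(t)}. \]
The \emph{norm} $\norm{H}$ of a subgroup $H\leq G$ is the least $t\geq 1$ such that $H\cap B(t)$ generates $H$. Schreier's lemma says that if $K\leq H$ and every coset of $K$ in $H$ meets $B(t)$, then $\norm{K}\leq 2t+\norm{H}$. In particular, $\norm{K}\leq 2[H:K]\norm{H}$.\smallskip

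\nid Groups act on the left. If $H$ acts on $D$, then $H^D$ is the induced permutation group and $H_{(D)}$ is the kernel. We call $H$ a \emph{giant} on $D$ if $H^D\geq\Alt(D)$. A finite group is \emph{big} if it has a section isomorphic to $\Alt(d)$ for some $d>\sqrt n$. The groups that are not big are closed under taking subgroups, quotients and extensions.

\paragraph{\textbf{1. Quoted results.}}

\begin{itemize}
\item[(A)] (Bamberg--Gill--Hayes--Helfgott--Seress--Spiga \cite{BGHHSS}.) If a generating set of $\Alt(d)$ or $\Sym(d)$ contains a nontrivial element moving at most $0.63d$ points, then the Cayley graph has diameter at most $d^C$.
\item[(B)] (Mar\'oti \cite{Mar}.) A primitive group $P$ of degree $d$ either has order at most $\exp(C(\log d)^2)$ or is a \emph{Cameron group}. The latter means that $\Alt(m)^r\leq P\leq\Sym(m)\wr\Sym(r)$ with $m\geq5$, acting on $r$--tuples of $k$--subsets of an $m$--set, where $1\leq k\leq m/2$ and $d=\binom{m}{k}^r$.
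\item[(C)] (Glasby--Praeger--Rosa--Verret \cite{GPRV}.) A primitive group of degree $d$ has composition length at most $\frac83\log_2 d$.
\item[(D)] On a connected Schreier graph with $N$ vertices and valency $v$, the lazy random walk is uniform up to relative error $\epsilon$ after $N^2v\log(N/\epsilon)$ steps (see \cite[Section 2]{BGHHSS}). On a Cayley graph of valency $v$ and diameter $\delta$, its spectral gap is at least $c/(v\delta^2)$ (see \cite{DSC}).
\end{itemize}

\nid A Cameron group that is not a giant is not $2$--transitive, and it has a faithful transitive action on $mr\leq d/2$ points.

\paragraph{\textbf{2. Growth along a sequence.}} Let $\by=(y_1,\dots,y_b)$ be a sequence of distinct points of $\Omega$. Let $G_j(t)$ be the subgroup generated by the elements of $B(t)$ that fix $y_1,\dots,y_{j-1}$, and let $G_\by(t)$ be generated by those that fix every point of $\by$. Put
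\[ O_j(t)=G_j(t)y_j,\qquad \Phi_\by(t)=\sum_{j=1}^b\log\abs{O_j(t)},\qquad \Psi_\by(t)=\log\abs{\set{g\by~:~g\in B(t)}}. \]

\begin{lemma}\label{Basic}
For $t,t'\geq1$ we have
\begin{itemize}
\item[(a)] $\Psi_\by(t)\leq\Phi_\by(2t)$ and $\Phi_\by(t)\leq\Psi_\by(n^2t)$.
\item[(b)] $\beta(t'+2t)-\beta(t)\geq\Psi_\by(t')-\Psi_\by(t)$.
\end{itemize}
\end{lemma}

\begin{proof}
If $g,g'\in B(t)$ agree on $y_1,\dots,y_{j-1}$, then $g'y_j\in gO_j(2t)$. This gives the first inequality. Each point of $O_j(t)$ is $g_jy_j$ for some $g_j\in G_j(t)$ of length at most $nt$. Different choices of these points give products $g_1\cdots g_b$ that differ on $\by$, which gives the second.

For (b), let $s$ be the number of elements of $B(2t)$ that fix $\by$. Then $\abs{B(t)}\leq s\,e^{\Psi_\by(t)}$ and $\abs{B(t'+2t)}\geq s\,e^{\Psi_\by(t')}$.
\end{proof}

\nid An interval $I$ of indices is a \emph{$t$--run} if $y_{j+1}\in O_j(t)$ whenever $j,j+1\in I$. The orbits $O_j(t)$ then decrease along $I$, so $y_j\in O_i(t)$ for all $i\leq j$ in $I$. A $t$--run is a $t'$--run for every $t'\geq t$, and it remains a run when points are appended to $\by$.

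\section{Least common multiples of subgroups}\label{LCMSection}

\paragraph{\textbf{1. The construction.}} Let $K_1,\dots,K_s\leq H\leq G$ with $1\leq s\leq n$. Begin with the normal closures of the $K_i$ in $H$. Pair them off and replace each pair by its commutator subgroup, carrying over an unpaired subgroup if there is one. Repeat until a single subgroup remains. We call it the \emph{common multiple of $K_1,\dots,K_s$ in $H$}. It lies in the normal closure of each $K_i$, and it has the following properties.
\begin{itemize}
\item It fixes pointwise each $H$--invariant set that some $K_i$ fixes pointwise.
\item It contains each perfect subgroup that lies in all the $K_i$.
\item If $H$ maps onto a nonabelian simple group in which every $K_i$ has nontrivial image, then it also maps onto that group.
\end{itemize}
The next estimate uses an argument of Milnor in the form given in \cite[Section 3]{EMST}.

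\begin{lemma}\label{LCMNorm}
If $H,K_1,\dots,K_s$ have norm at most $\lambda$, then every subgroup in this construction has norm at most $n^5\lambda$.
\end{lemma}

\begin{proof}
Conjugate a subset of $H$ by all words of length at most $i$ in short generators of $H$. The subgroups so generated increase with $i$, and stop increasing only at the normal closure. Subgroup chains in $G$ have length at most $n^2$. So passing to the normal closure adds at most $2n^2\norm{H}$ to the length of the generators. For $M,M'\lhd H$, the group $[M,M']$ is the normal closure of the commutators of generators. Hence
\begin{equation}\label{CommutatorNorm}
\norm{[M,M']}\leq4\max\set{\norm{M},\norm{M'}}+2n^2\norm{H}.
\end{equation}
After $j$ rounds of pairing, the norms are therefore at most $4^j(1+3n^2)\lambda-n^2\lambda$. Finally, $4^j\leq4n^2$.
\end{proof}

\paragraph{\textbf{2. Two lemmas on transitive actions.}}

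\begin{lemma}\label{Kill}
Let $H\leq G$ act transitively on a set $O$ with $\abs{O}\leq n$, and suppose that $H^O$ is not big. Let $R$ be the last term of the derived series of $H_{(O)}$. Then there is $K\lhd H$ with
\[ R\leq K\leq H_{(O)},\qquad \norm{K}\leq\Delta(\sqrt n)\,n^{C\log n}\norm{H}. \]
\end{lemma}

\begin{proof}
Put $A=3\Delta(\sqrt n)\exp(C(\log n)^2)$, with $C$ as in (B). We prove the bound $An^{12\log_2\abs{O}}\norm{H}$ by induction on $\abs{O}$. If $H^O$ is a giant, its degree is at most $\sqrt n$. In that case, and also when $\abs{H^O}\leq\exp(C(\log n)^2)$, Schreier's lemma lets us take $K=H_{(O)}$. If $H^O$ is any other Cameron group, we apply the inductive hypothesis to its action on $mr$ points.

By (B), it remains to treat the case where there is a block $Z$ with $1<\abs{Z}<\abs{O}$. Its stabilizer $H_Z$ has norm at most $2n\norm{H}$. Apply the inductive hypothesis to the action of $H$ on the blocks and to the action of $H_Z$ on $Z$. We obtain $K'\lhd H$ preserving every block and $K''\lhd H_Z$ fixing $Z$ pointwise. Both contain the perfect group $R$, and both have norm at most
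\[ \lambda=2nAn^{12(\log_2\abs{O}-1)}\norm{H}. \]
The group $[K',K'']$ lies in $K'\cap K''$ and contains $R$. By (\ref{CommutatorNorm}), applied in $H_Z$, its norm is at most $3n^2\lambda$. Conjugating it by elements of $H$ of length at most $n\norm{H}$ gives, for each block, a subgroup of $K'$ that fixes the block pointwise, contains $R$, and has norm at most $4n^2\lambda$. Their common multiple in $K'$ contains $R$ and acts trivially on $O$. Its normal closure $K$ in $H$ has norm at most $5n^7\lambda$, which completes the induction.
\end{proof}

\begin{lemma}\label{Quotient}
If a transitive group $H$ of degree $d$ maps onto $\Alt(5)^k$, then $k\leq3\log_2d$.
\end{lemma}

\begin{proof}
For primitive groups this follows from (C). Otherwise, take a nontrivial system of $s$ blocks, with kernel $K$, and let $Z$ be one block. The image of $K$ is a product of $k'$ of the factors. By induction, $k-k'\leq3\log_2s$.

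Let $\pi:H\to\Alt(5)$ be the projection to one of these $k'$ factors. We claim that $\pi(H_{(Z)})=1$. If not, then $\pi(H_{(Z)})=\Alt(5)$, since $H_{(Z)}$ is normalized by $K$. As $[K,H_{(Z)}]\leq K_{(Z)}$, the group $K_{(Z)}$ maps onto $\Alt(5)$. By conjugation, so does $K_{(Z')}$ for every block $Z'$. An iterated commutator of these normal subgroups of $K$ is trivial and yet maps onto $\Alt(5)$. This contradiction proves the claim. Thus $(H_Z)^Z$ maps onto $\Alt(5)^{k'}$, and $k'\leq3\log_2(d/s)$ by induction.
\end{proof}

\paragraph{\textbf{3. The support hypothesis.}} Let $L\geq1$ be a parameter, to be chosen in Section \ref{DiameterSection}. Put $\Lambda=\Delta(\sqrt n)\,n^{C_1\log n}L$. Here $C_1$ is chosen so that, when $\norm{H}\leq L$, a common multiple in $H$ of subgroups supplied by Lemma \ref{Kill} has norm at most $\Lambda$. We will derive a contradiction from the hypothesis
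\begin{equation}\tag{$*$}
\text{every nontrivial element of $B(\Lambda)$ moves more than $n/2$ points.}
\end{equation}
Part (a) of the next result is in the spirit of Babai's unaffected stabilizers lemma \cite{Bab16}.

\begin{prop}\label{Big}
Assume $(*)$, and let $H\leq G$ have norm at most $L$.
\begin{itemize}
\item[(a)] If $H$ maps onto $\Alt(5)^k$ with $k\geq6\log_2n$, then $H$ is big.
\item[(b)] If $H$ is big, then more than $n/2$ points lie in orbits $O$ for which $H^O$ is big.
\item[(c)] If $K_1,\dots,K_s\leq H$ are big, $s\leq n$, and $H$ and all the $K_i$ have norm at most $L/n^5$, then their common multiple in $H$ is big.
\end{itemize}
\end{prop}

\begin{proof}
For each orbit $O$ with $H^O$ not big, let $K_O$ be given by Lemma \ref{Kill}.

(a) Suppose that $H$ is not big. The image of $H_{(O)}$ in $\Alt(5)^k$ is a product of factors, so it is perfect and equals the image of $K_O$. By Lemma \ref{Quotient} it omits at most $k/2$ factors. Hence some factor lies in the image of $K_O$ for a family of orbits covering at least $n/2$ points. The common multiple of these $K_O$ is nontrivial, has norm at most $\Lambda$, and fixes those points. This contradicts $(*)$.

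(b) Let $\Omega'$ be the union of the orbits with $H^O$ not big. We may assume it is nonempty. Then $H^{\Omega'}$ is not big, so $H_{(\Omega')}$ is big, and the last term of its derived series is nontrivial. This term lies in every $K_O$, and hence in their common multiple. The common multiple fixes $\Omega'$ pointwise, so $\abs{\Omega'}<n/2$ by $(*)$.

(c) By Lemma \ref{LCMNorm}, it is enough to show that $[M_1,M_2]$ is big whenever $M_1,M_2\lhd H$ are big and have norm at most $L$. By (b), there is a point $y$ such that each $M_j$ induces a big group on $M_jy$. So both induce big groups on $O=Hy$.

Take a maximal chain of blocks $O=Z_0\supset Z_1\supset\dots\supset Z_h=\set{y}$. The stabilizer of $Z_{i-1}$ induces a primitive group $P_i$, of degree $d_i$, on the translates of $Z_i$ inside $Z_{i-1}$. Let $N_i$ be the kernel of the action of $H$ on all translates of $Z_i$. The quotient $(M_j\cap N_{i-1})/(M_j\cap N_i)$ embeds in a direct power of the image of $M_j\cap N_{i-1}$ in $P_i$. So for each $j$ this image is big for some $i$, and then $d_i>\sqrt n$. Since $\prod d_i\leq n$, the same $i$ serves for $j=1$ and $j=2$.

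A big group has order at least $\lfloor\sqrt n\rfloor!/2$, so $P_i$ is a Cameron group by (B). As $r\leq\log_2n$, we must have $m>\sqrt n$, and then $m^r\leq n$ forces $r=1$. The two images are nontrivial normal subgroups of $P_i$. They therefore contain $\Alt(m)$, and so does their commutator. Thus $[M_1,M_2]$ is big.
\end{proof}

\section{Lower bounds for growth}\label{GrowthSection}

\nid In this section we show that, under $(*)$, long runs force balls to grow. We then prove a converse, which does not need $(*)$. Put $L'=L/n^{5\log_2n+5}$.

\paragraph{\textbf{1. Dominant orbits.}} We first extend a given sequence until its stabilizer is no longer big. The important point is that the new points can be taken from nested orbits.

\begin{lemma}\label{Extension}
Assume $(*)$ and let $1\leq\ell\leq L'$. Every sequence $\bx$ extends to a sequence $\by$ such that $G_\by(\ell)$ is not big and the new indices split into consecutive $\ell$--runs $I_1,\dots,I_q$ with $0\leq q\leq\log_2n$. If $a_i$ is the first index of $I_i$, then
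\[ \abs{O_j(\ell)}>\tfrac12\abs{O_{a_i}(\ell)}\quad\text{for }j\in I_i,\qquad\qquad y_{a_{i+1}}\in O_{a_i}(\ell)\quad\text{for }i<q. \]
\end{lemma}

\begin{proof}
Call $D\subseteq\Omega$ \emph{$\lambda$--dominant} for $H$ if no big subgroup of $H$ of norm at most $\lambda$ fixes $D$ pointwise. This property passes to subgroups of $H$.

Suppose that $D$ is nonempty, $H$--invariant and $\lambda$--dominant for $H$, where $n^5\norm{H}\leq\lambda\leq L$. Then some $H$--orbit in $D$ is $\lambda/n^5$--dominant for $H$. Otherwise, each of these orbits is fixed pointwise by a big subgroup of $H$ of norm at most $\lambda/n^5$. The common multiple of these subgroups fixes $D$ pointwise and has norm at most $\lambda$. It is big by Proposition \ref{Big}(c), which is a contradiction.

We build $\by$ in stages. Throughout, $H$ denotes $G_\by(\ell)$ for the sequence $\by$ built so far. The set $D_0=\Omega$ is $L$--dominant for $H$. At the start of stage $i$, we have an $H$--invariant set $D_{i-1}$ that is $L/n^{5(i-1)}$--dominant for $H$. If $H$ is not big, we stop. Otherwise we choose an $H$--orbit $D_i\subseteq D_{i-1}$ that is $L/n^{5i}$--dominant. As $H$ is itself big and of norm at most $\ell$, we have $\abs{D_i}\geq2$. While $H$ has an orbit of more than $\abs{D_i}/2$ points in $D_i$, we append a point of that orbit and update $H$. These large orbits are nested, so the new indices form an $\ell$--run $I_i$, with $O_{a_i}(\ell)=D_i$.

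When the stage ends, every $H$--orbit in $D_i$ has at most $\abs{D_i}/2$ points. Hence $\abs{D_{i+1}}\leq\abs{D_i}/2$, and there are at most $\log_2n$ stages. The bound $\ell\leq L'$ ensures that $L/n^{5i}\geq\ell$ whenever we need it.
\end{proof}

\paragraph{\textbf{2. The counting inequality.}} If $G_\by(\ell)$ is not big, then short elements cannot permute the points of $\by$ freely.

\begin{lemma}\label{Rigid}
Assume $(*)$. Suppose that $n\leq\ell\leq L$ and that $G_\by(\ell)$ is not big. Let $Y$ be the set of points of $\by$, and let $W\subseteq Y$. Then there is $U\subseteq W$ with $\abs{U}\geq\abs{W}/4-15\log n$ such that every element of $B(2\ell/n)$ that preserves $U$ and fixes $Y\setminus U$ pointwise also fixes $U$ pointwise.
\end{lemma}

\begin{proof}
Let $Q(t)$ be the set of permutations of $Y$ induced by elements of $B(t)$ that preserve $Y$. Call a triple in $Y$ \emph{good} if it supports a $3$--cycle in $Q(8\ell/n)$. A \emph{cluster} is a set of five or six points that is the union of a connected family of good triples. The alternating group of a cluster is generated by the corresponding $3$--cycles, so it lies in $Q(C\ell/n)$.

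Put $k=\lceil6\log_2n\rceil$, and suppose that there are $k$ disjoint clusters. Choose five points in each, and let $P$ be generated by lifts to $B(C\ell/n)$ of the even permutations of these five-point sets. Then $P^Y=\Alt(5)^k$. Schreier's lemma gives $\norm{P_{(Y)}}\leq(2k+1)C\ell/n\leq\ell$, so $P_{(Y)}\leq G_\by(\ell)$. Thus $P$ is not big, contrary to Proposition \ref{Big}(a).

Remove a maximal disjoint family of clusters from $W$. The remaining set $W'$ has at least $\abs{W}-6k$ points and contains no cluster. So the good triples inside $W'$ form connected components of at most four points. Keeping at most two points of each component, we obtain $V\subseteq W'$ with $\abs{V}\geq\abs{W'}/2$ that contains no good triple.

We finish with Bochert's argument. Call a set \emph{rigid} if it contains the support of no nontrivial element of $Q(2\ell/n)$. Let $U_1$ be a maximal rigid subset of $V$, and let $U_2$ be a maximal rigid subset of $V\setminus U_1$. Suppose that $x\in V\setminus(U_1\cup U_2)$. For $i=1,2$, some element of $Q(2\ell/n)$ is supported in $U_i\cup\set{x}$ and moves $x$. The two supports meet only in $x$, so the commutator is a $3$--cycle in $Q(8\ell/n)$ supported in $V$. This is impossible. Hence $V=U_1\cup U_2$, and we take $U$ to be the larger part.
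\end{proof}

\nid A \emph{piece} is an $\ell$--run on which $\abs{O_j(2\ell)}\geq\frac12\abs{O_a(2\ell)}$, where $a$ is its first index. We call $a$ the \emph{marker} of the piece. Grouping indices by the value of $\lfloor\log_2\abs{O_j(2\ell)}\rfloor$ cuts any $\ell$--run into at most $2\log n$ pieces.

Suppose that all the indices of $\by$ have been split into pieces. To each marker $a$ we may assign a \emph{parent}, which is a marker $p<a$ with $y_a\in O_p(\ell)$. Set $N_a=\abs{O_p(2\ell)}$ if $a$ has parent $p$, and $N_a=n$ if it has none. The \emph{cost} of $a$ is $\log(N_a/\abs{O_a(2\ell)})$.

\begin{prop}\label{Counting}
Keep the hypotheses of Lemma \ref{Rigid}. Suppose that $w$ indices are not markers, that at most $J$ pieces have more than one index, and that $w\geq500\max\set{J,\log n}$. If the costs of the markers sum to $\kappa$, then
\[ \Phi_\by(2\ell)-\Psi_\by(\ell/n)\geq\frac w5\log\frac{w}{500J}-\kappa. \]
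\end{prop}

\begin{proof}
Apply Lemma \ref{Rigid} to the set of points whose indices are not markers. This gives $U$ with $u=\abs{U}\geq w/5$. The \emph{record} of $g\in B(\ell/n)$ lists the image of each point of $Y\setminus U$ and, for each piece, the image of its points in $U$ as an unordered set. By the choice of $U$, two elements with the same record agree on $\by$. We bound the number of records by revealing them one piece at a time.

Suppose that $g,g'\in B(\ell/n)$ have the same record on all pieces before the marker $a$, and that $gy_a=g'y_a$. Then $z=g^{-1}g'$ permutes $\set{y_1,\dots,y_{a-1}}$, fixes $y_a$, and has length at most $2\ell/n$. Therefore $zG_a(\ell)z^{-1}\leq G_a(2\ell)$, and so
\[ g'O_a(\ell)=gzO_a(\ell)\subseteq gO_a(2\ell). \]
Thus, once the earlier pieces and the image of $y_a$ are revealed, the image of $O_a(\ell)$ is confined to a known set of $\abs{O_a(2\ell)}$ points.

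It follows that each marked point $y_a$ has at most $N_a$ possible images, given what precedes it. If the rest of its piece has $w_a$ points, of which $u_a$ lie in $U$, then these add at most $\abs{O_a(2\ell)}^{w_a}/u_a!$ possibilities. By the definitions of piece and cost,
\[ \Psi_\by(\ell/n)\leq\sum_a\pr{\log N_a+w_a\log\abs{O_a(2\ell)}-\log u_a!}\leq\Phi_\by(2\ell)+\kappa+w\log2-\sum_a\log u_a!. \]
At most $J$ of the $u_a$ are nonzero. So convexity gives $\sum_a\log u_a!\geq u\log(u/eJ)\geq\frac w5\log(w/5eJ)$. Since $2^5\cdot5e<500$, the result follows.
\end{proof}

\nid We use this inequality in two ways. For short sequences the costs must be made to telescope. For long ones they are negligible.

\begin{cor}\label{ShortStep}
There is a constant $C_2$ with the following property. Assume $(*)$ and let $1\leq t\leq L'/n$. If some sequence of length $b\geq C_2\log n$ is a single $t$--run, then $\beta(n^4t)\geq\beta(t)+b$.
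\end{cor}

\begin{proof}
Put $\ell=nt$ and extend the sequence to $\by$ by Lemma \ref{Extension}. Cut the original run into at most $J=2\log n$ pieces, and make every new index a piece by itself. Then $w\geq b/2$.

Give each marker of the original run, except the first, the preceding marker as parent. The costs of all these markers telescope to at most $\log n$. Give $a_{i+1}$ the parent $a_i$, and give $a_1$ no parent. These costs also telescope to at most $\log n$. Give every other new index $j$ the parent $j-1$. If $j$ is the last index of $I_i$, the costs of this kind in $I_i$ sum to
\[ \log\frac{\abs{O_{a_i}(2\ell)}}{\abs{O_j(2\ell)}}\leq\log2+\log\frac{\abs{O_{a_i}(2\ell)}}{\abs{O_{a_i}(\ell)}}. \]
Hence $\kappa\leq3\log n+\Phi_\by(2\ell)-\Phi_\by(\ell)$.

Put $\gamma=\Phi_\by(2\ell)-\Psi_\by(t)$. Lemma \ref{Basic}(a) gives $\Psi_\by(t)\leq\Phi_\by(\ell)$, so $\kappa\leq3\log n+\gamma$. If $C_2$ is large enough, Proposition \ref{Counting} yields
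\[ 2\gamma\geq\frac b{10}\log\frac{b}{2000\log n}-3\log n\geq2b. \]
By Lemma \ref{Basic}(a), $\Psi_\by(2n^3t)-\Psi_\by(t)\geq b$. Now apply Lemma \ref{Basic}(b).
\end{proof}

\begin{cor}\label{LongStep}
Assume $(*)$ and let $1\leq t\leq L'/n$. Suppose that $\bx$ has length at least $(\log n)^{10}$ and splits into at most $(\log n)^3$ $t$--runs. Then $\bx$ extends, by at most $\log_2n$ further $nt$--runs, to a sequence $\by$ whose length $b$ satisfies
\[ \Psi_\by(n^4t)\geq\Psi_\bx(t)+\tfrac1{25}\,b\log b. \]
\end{cor}

\begin{proof}
Put $\ell=nt$ and extend $\bx$ by Lemma \ref{Extension}. Cut the runs into at most $J=4(\log n)^4$ pieces in all, and assign no parents. Then $\kappa\leq4(\log n)^5$, $w\geq b/2$ and $w/(500J)\geq\sqrt b$. So Proposition \ref{Counting} gives $\Phi_\by(2\ell)-\Psi_\by(t)\geq\frac1{25}b\log b$. Finally, $\Psi_\by(n^4t)\geq\Phi_\by(2\ell)$ and $\Psi_\by(t)\geq\Psi_\bx(t)$.
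\end{proof}

\paragraph{\textbf{3. From growth to runs.}} We need an extension of Babai's splitting lemma \cite{Bab82}. The first case of the proof is his argument.

\begin{lemma}\label{Splitting}
Let $D$ be a set of $d$ points with $d$ large, and let $S$ generate a giant on $D$. Suppose that $H\leq\Sym(D)$ has no orbit of size at least $0.9d$ on which it is a giant. Then there are $h_1,\dots,h_s$, with $s\leq C\log d$ and each $h_i$ a word of length at most $d^C$ in $S$, such that
\[ I=\bigcap_{i=1}^s h_iHh_i^{-1} \]
has a subgroup $I_0$ of index at most $\exp(C(\log d)^2)$ whose elements all move at most $d/2$ points.
\end{lemma}

\begin{proof}
Passing to a generating subset, we may assume that $\abs{S}\leq d^2$. By (D), there is a random word $h$ of length at most $d^C$ such that the image under $h^{-1}$ of any tuple of at most six distinct points is uniform up to relative error $d^{-10}$. Each expectation below is a sum of $O(d^4)$ terms, each bounded by $1$ and depending on the preimages of at most six points. We may therefore compute as if $h$ were uniform on $\Sym(D)$, with error $O(d^{-6})$.\smallskip

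\nid \emph{Case 1: every orbit of $H$ has fewer than $0.9d$ points.} Two given points lie in different orbits of $hHh^{-1}$ with probability at least $0.09$. So some $C\log d$ conjugates separate all pairs, and $I=1$.\smallskip

\nid \emph{Case 2: $H$ is $2$--transitive on an orbit $O$ with $\abs{O}\geq0.9d$.} By (B), $\abs{H^O}\leq\exp(C(\log d)^2)$. Take $I=H$ and $I_0=H_{(O)}$.\smallskip

\nid \emph{Case 3: $H$ has an orbit $O$ with $\abs{O}\geq0.9d$ on which it is not $2$--transitive.} A smallest orbit on ordered pairs of distinct points of $O$ is an $H$--invariant directed graph. All its in-degrees and out-degrees equal some $\delta$ with $1\leq\delta\leq(\abs{O}-1)/2$. Let $N(u)$ be the set of out-neighbours of $u$, taken to be empty when $u\notin O$. Put $N_h(y)=hN(h^{-1}y)$. Every $g\in hHh^{-1}$ satisfies $gN_h(y)=N_h(gy)$.

Fix $x_0\in D$. We will take $I_0$ to be the stabilizer of $x_0$ in $I$. Our first task is to produce an $I_0$--invariant set $V$ with
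\begin{equation}\label{VSize}
\frac{d}{100\delta}\leq\abs{V}\leq\frac d{50}.
\end{equation}
Start with $V=\set{x_0}$, and suppose that $\abs{V}<d/(100\delta)$. For distinct $x,x',z$, the probability that $z\in N_h(x)$ is $p=\abs{O}\delta/(d(d-1))\geq0.9\delta/d$. The probability that $z\in N_h(x)\cap N_h(x')$ is at most $p\delta/(d-2)$. By inclusion--exclusion, each $z\notin V$ lies in $V'=V\cup\bigcup_{x\in V}N_h(x)$ with probability at least $0.99p\abs{V}$. Thus some value of $h$ gives $\abs{V'}\geq1.5\abs{V}$, while always $\abs{V'}\leq2\delta\abs{V}\leq d/50$. Add this $h$ to the list of $h_i$ and replace $V$ by $V'$. After $O(\log d)$ steps we reach (\ref{VSize}).

Now put $f_h(y)=\abs{N_h(y)\cap V}$ and $\mu=\abs{V}\delta/d\geq1/100$. Fix distinct $y,y'\notin V$. We claim that $\xi=f_h(y)-f_h(y')$ is nonzero with probability at least $c$. Let $u=h^{-1}y$ and $u'=h^{-1}y'$, and let $A$ be the event that $u,u'\in O$. Given $u,u'\in O$, the variable $\xi$ is the sum of $\abs{V}$ samples, drawn without replacement, of the function $1_{N(u)}-1_{N(u')}$ on $D\setminus\set{u,u'}$. This function takes values in $\set{0,\pm1}$, has sum in $\set{0,\pm1}$, and is nonzero at $\nu\leq2\delta$ points. The variance formula for sampling without replacement gives
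\[ \E[\xi^2\mid u,u']\geq\frac{\abs{V}\nu}{2d}. \]
Counting the triples $(z,u,u')$ gives
\[ \E[\nu1_A]=\frac{2\abs{O}\delta(\abs{O}-1-\delta)}{d(d-1)}\geq0.8\,\delta, \]
so $\E[\xi^21_A]\geq0.4\mu$. By Hoeffding's comparison theorem \cite[Theorem 4]{Hoe}, the conditional fourth moment is at most its value for sampling with replacement. Expanding the latter gives $\E[\xi^41_A]\leq C(1+\mu+\mu^2)\leq C\mu^2$. The claim follows from the Cauchy--Schwarz inequality.

We can therefore add $O(\log d)$ more elements $h_i$ so that the functions $f_{h_i}$ separate all pairs of points outside $V$. The group $I_0$ preserves $V$ and each $f_{h_i}$, so it fixes every point outside $V$. Its index in $I$ is at most $d$.
\end{proof}

\begin{prop}\label{Conversion}
There are constants $c_0,C_3>0$ with the following property. If $t\geq1$ and $\beta(t)\geq\eta$, where $C_3(\log n)^2\leq\eta\leq\sqrt n$, then some sequence of length at least $c_0\eta/\log n$ is a single $n^{C\log n}t$--run.
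\end{prop}

\begin{proof}
Let $w=\lfloor\epsilon\eta/(\log n)^2\rfloor$, where $\epsilon$ is a small constant and $C_3$ is large in terms of $\epsilon$. We choose $w$ points in each of $\lceil\log n\rceil$ rounds. After $i$ rounds we will have:
\begin{itemize}
\item a scale $t_i\leq n^{Ci}t$ and a group $H_i$ of norm at most $t_i$ that fixes all the points chosen so far;
\item an $H_i$--orbit $D_i$, with $\abs{D_i}\geq0.9^in\geq n^{0.8}$, on which $H_i$ is a giant;
\item a set $Y_i\subseteq H_i\cap B(t_i)$, whose elements act differently on $D_i$, with $\log\abs{Y_i}\geq\eta-iw\log n\geq\eta/2$.
\end{itemize}
We start with $t_0=t$, $H_0=G$, $D_0=\Omega$ and $Y_0=B(t)$.

Suppose first that some element of $H_i\cap B(2t_i)$ acts nontrivially on $D_i$ and moves at most half of its points. By (A), every even permutation of $D_i$ is induced by an element of length at most $n^Ct_i$. Then any $\abs{D_i}-2$ distinct points of $D_i$ form an $n^Ct_i$--run, and we are done. So we assume that there is no such element.

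Put $t_{i+1}=(2+2n^C)t_i$, with $C$ as in Lemma \ref{Splitting}. For $R\subseteq D_i$, let $H_R$ be generated by the elements of $H_i\cap B(t_{i+1})$ that fix $R$ pointwise.\smallskip

\nid \textbf{Claim.} \emph{If $\abs{R}\leq w$, then $H_R$ is a giant on an orbit $D_R\subseteq D_i$ with $\abs{D_R}\geq0.9\abs{D_i}$.}\smallskip

\nid If not, apply Lemma \ref{Splitting} to the group that $H_R$ induces on $D_i$, taking the $h_j$ in $H_i\cap B(n^Ct_i)$. Suppose that $g,g'\in Y_i$ are distinct and agree on $\bigcup_jh_jR$. Then $h_j^{-1}g^{-1}g'h_j\in H_R$ for every $j$, so $g^{-1}g'$ induces an element of $I$. This element is nontrivial, so by our assumption it is not in $I_0$. Hence
\[ \log\abs{Y_i}\leq sw\log n+\log[I:I_0]\leq C\epsilon\eta+C(\log n)^2<\eta/2. \]
This contradiction proves the claim.\smallskip

\nid Starting from $R=\emptyset$, add a point of $D_R$ to $R$, and do this $w$ times. The orbits $D_R$ decrease, because each contains more than half of $D_i$. For the final $R$, put $H_{i+1}=H_R$ and $D_{i+1}=D_R$. Take a largest subset of $Y_i$ whose elements agree on $R$, and multiply it on the left by the inverse of one of its elements. This gives $Y_{i+1}\subseteq H_{i+1}\cap B(2t_i)$ with $\abs{Y_{i+1}}\geq\abs{Y_i}/n^w$. If $g,g'\in Y_{i+1}$ agree on $D_{i+1}$, then $g^{-1}g'\in B(2t_i)$ moves at most a tenth of $D_i$. It is then trivial on $D_i$, and so $g=g'$. This completes the round.

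Each chosen point lies in an orbit $D_R$ that also contains all later points. This is an orbit of a group that fixes all earlier points and has norm at most $n^{C\log n}t$. So the chosen points form a run at that scale, and its length is $w\lceil\log n\rceil\geq c_0\eta/\log n$.
\end{proof}

\section{The proof of Theorem \ref{Diameter}}\label{DiameterSection}

\nid The plan is as follows. Assuming $(*)$, we alternate Proposition \ref{Conversion} with Corollary \ref{ShortStep} to obtain a run of length $(\log n)^{10}$. From there, Corollary \ref{LongStep} makes $\Psi$ grow until it exceeds its largest possible value. So $(*)$ fails, and (A) bounds the diameter.

\begin{proof}[Proof of Theorem \ref{Diameter}]
Set $L=\exp(C_4(\log n)^2\log\log n)$ and assume $(*)$. Every scale below is at most $\exp(C(\log n)^2\log\log n)$, with $C$ independent of $C_4$. We choose $C_4$ so large that all of them are at most $L'/n$.

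Let $\eta_0=\max\set{C_3,C_2/c_0}(\log n)^2$. Since $\abs{B(t)}\geq\min\set{t,\abs{G}}$, we have $\beta(t)\geq\eta_0$ for $t=\lceil e^{\eta_0}\rceil$.

Suppose that $\beta(t)\geq\eta$, where $\eta_0\leq\eta\leq\sqrt n$. Proposition \ref{Conversion} gives a run at scale $n^{C\log n}t$ of length at least $c_0\eta/\log n\geq C_2\log n$. It remains a run at every larger scale. Applying Corollary \ref{ShortStep} to it $\lceil(\log n)/c_0\rceil$ times in succession, we get
\[ \beta(n^{C\log n}t)\geq2\eta. \]
After $O(\log\log n)$ such doublings, $\beta$ is at least $(\log n)^{12}$. One more use of Proposition \ref{Conversion} gives a sequence $\by_0$ of length at least $(\log n)^{10}$ that is a single $t_0$--run, with $t_0\leq\exp(C(\log n)^2\log\log n)$.

Now apply Corollary \ref{LongStep} repeatedly. This gives sequences $\by_i$, of length $b_i$, at the scales $t_i=n^{4i}t_0$. We take $O(\log n\log\log n)$ steps, so the number of runs stays below $(\log n)^3$. Put $\psi_i=\Psi_{\by_i}(t_i)$. Then $\psi_1\geq e$, and $\psi_i\leq b_{i+1}\log n\leq b_{i+1}^2$. For $i\geq1$ it follows that
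\[ \psi_{i+1}\geq\psi_i+\tfrac1{25}\,b_{i+1}\log b_{i+1}\geq\psi_i\pr{1+\frac{\log\psi_i}{50\log n}}. \]
We always have $\psi_i\leq n\log n$, and $\log(1+x)\geq x/2$ for $0\leq x\leq1$. Therefore
\[ \log\psi_{i+1}\geq\pr{1+\frac1{100\log n}}\log\psi_i. \]
After $O(\log n\log\log n)$ steps we have $\psi_i>n^2$, which is a contradiction.

Thus $B(\Lambda)$ contains a nontrivial element that moves at most $n/2$ points. By (A), the diameter of $G$ is at most $n^C\Lambda$. The generating set was arbitrary, so
\[ \log\Delta(n)\leq\log\Delta(\sqrt n)+C(\log n)^2\log\log n \]
for all large $n$. Iterating this inequality gives a geometric series, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Transitive}]
For a nonabelian simple group $T$, let $m(T)$ be the least index of a proper subgroup, and let $\operatorname{diam}T$ be the largest diameter of its connected Cayley graphs. By \cite[Corollary 1.5]{EMST}, a transitive group of degree $n$ has diameter $O(n^{32+7\theta})$. Here $\theta$ is the maximum of $1$ and the ratios $\log\operatorname{diam}T/\log m(T)$ over the nonabelian composition factors $T$.

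If a subgroup of $\Sym(n)$ maps onto $T$, then the first term of a point stabilizer chain that fails to do so shows that $m(T)\leq n$. For alternating $T$, the ratio is $O(\log n\log\log n)$ by Theorem \ref{Diameter}. For any other $T$, (B) gives $\abs{T}\leq\exp(C(\log m(T))^2)$, so the ratio is $O(\log n)$.
\end{proof}

\nid Two features of the proof of Theorem \ref{Diameter} keep it from giving a polynomial bound. It needs a ball with $\exp(C(\log n)^2)$ elements to begin, and we obtain that ball from linear growth alone. Also, each later step multiplies the scale by a power of $n$, but is only guaranteed to multiply $\Psi$ by $1+c\log\Psi/\log n$. The second feature accounts for the factor $\log\log n$.

\section{The proofs of Theorems \ref{Divisibility} and \ref{Laws}}\label{LawSection}

\nid We now follow the scheme of Kozma and Thom \cite{KT}, giving the details in order to track the exponent. Let $F_2$ be free on $x,y$. We use the following form of \cite[Proposition 4.1]{BM}: any $N$ nontrivial words of length at most $\lambda$ have a \emph{common multiple} of length $O(\lambda N^2)$. This is a nontrivial word that lies in the normal closure of each of them.

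\begin{proof}[Proof of Theorem \ref{Laws}]
Put $\phi(n)=(\log n)^2\log\log(8n)$. For large $n$, we construct a family of nontrivial words such that every pair generating a transitive group of degree at most $n$ satisfies one of them.\smallskip

\nid \emph{Giants.} Suppose that a pair generates a giant of degree $k$, where $5\leq k\leq n$. By (D), a lazy random word $v$ of length $Cn^2\Delta(n)^2$ takes each value in the group with at least half the uniform probability. So $v$ evaluates to a cycle of length $k$ or $k-1$ with probability at least $1/(2n)$. There are at most $n^{2n+1}$ pairs to consider, and $n^{2n+1}e^{-n^2/2}<1$. Hence there are $n^3$ words $v_i$ of this length such that, on every such pair, some $v_i$ evaluates to such a cycle. We put $v_i^j$ in the family for each nontrivial $v_i$ and each $1\leq j\leq n$. By Theorem \ref{Diameter}, these words have length at most $\exp(C\phi(n))$.\smallskip

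\nid \emph{Groups of small order.} We add a common multiple of the words $x^j$ with $1\leq j\leq\exp(C(\log n)^2)$, where $C$ is the constant in (B). It has length $\exp(O((\log n)^2))$, and it is a law for every primitive group of degree at most $n$ that is not a Cameron group.\smallskip

\nid \emph{Wreath products.} For $2\leq a\leq n/2$, put $b=\lfloor n/a\rfloor$. Let $u$ and $v$ be shortest laws for $\Sym(a)$ and $\Sym(b)$. Some conjugate $v'$ of $v$ by a generator does not commute with $v$, and then $v,v'$ freely generate a free group. So $u(v,v')$ is a nontrivial law for $\Sym(a)\wr\Sym(b)$, of length at most $3\alpha(a)\alpha(b)$. We add it to the family. Every imprimitive transitive group of degree at most $n$ embeds in one of these wreath products. So does every Cameron group of degree at most $n$ that is not a giant, since $2mr\leq n$ for such a group.\smallskip

\nid The family has $O(n^4)$ members. Their common multiple vanishes on each orbit of each pair in $\Sym(n)$, so it is a law for $\Sym(n)$. Hence, for some constant $C_5$,
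\[ \log\alpha(n)\leq C_5\log n+\max\set{C_5\phi(n),\ \max_{2\leq a\leq n/2}\bigl(\log\alpha(a)+\log\alpha(\lfloor n/a\rfloor)\bigr)}. \]
For $2\leq a\leq n/2$ we have
\[ \phi(a)+\phi(\lfloor n/a\rfloor)\leq\phi(n)-2\log a\,\log(n/a)\leq\phi(n)-\log2\,\log n. \]
By induction, $\log\alpha(n)\leq C_6\phi(n)$ for all $n\geq2$, provided that $C_6\geq3C_5$ is large enough to cover the small values of $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Divisibility}]
Embed $F_2$ in $\Gamma$, and let $K$ bound the $X$--lengths of $x$ and $y$. Put
\[ k=\left\lfloor\exp\pr{c\sqrt{\log n/\log\log n}}\right\rfloor, \]
where $c$ is a small absolute constant. For large $n$, Theorem \ref{Laws} gives a law $w$ for $\Sym(k)$ of length at most $\sqrt n\leq n/K$. Thus $w$ is a nontrivial element of $\Gamma$ of $X$--length at most $n$. It acts trivially on the cosets of any subgroup of $\Gamma$ of index at most $k$, and so it lies in every such subgroup. Therefore $\D_\Gamma(w)\geq k+1$.
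\end{proof}

\end{document}
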